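# Canonical bases are Lefschetz thimbles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Frenkel, Kirillov and Varchenko represented the dual canonical basis of a tensor product of $U_q(\mathfrak{sl}_2)$-modules by twisted cycles. They asked for an extension to other Lie algebras, and for a direct link with the critical points of the master function. We solve both problems for every symmetrizable Kac–Moody algebra. When the marked points are real, the Lefschetz thimbles of the master function give the dual canonical basis, and the opposite thimbles give the canonical basis. In general one must include thimbles of critical points at infinity. We prove that these are not needed once enough generic marked points are added: the Bethe ansatz is then complete.

## 1. Introduction

Hypergeometric solutions of the Knizhnik–Zamolodchikov equations are integrals of a power of a rational function $\Phi$, the *master function* [SV]. The twisted cycles of integration correspond to vectors in tensor products of quantum group modules [V1]. For $\mathfrak{sl}_2$, Frenkel, Kirillov and Varchenko [FKV] showed that the dual of Lusztig's canonical basis is represented by products of non-crossing arcs. They left two problems.

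1. Find the cycles representing the dual canonical basis for an arbitrary simple Lie algebra.
2. Connect these cycles with the critical points of $\Phi$, from which Varchenko [V2] had obtained the crystal basis for $\mathfrak{sl}_2$.

**Previous results.** Quantum groups and their modules have topological models in all types [V1, BFS, BM]. To our knowledge the canonical basis has not been located in them beyond $\mathfrak{sl}_2$. The natural generalization of arc diagrams gives the wrong basis already for $\mathfrak{sl}_3$ [KK].

On the second problem, the strongest result is at the level of crystals. For semisimple Lie algebras, Halacheva, Kamnitzer, Rybnikov and Weekes [HKRW] identify the monodromy of real Gaudin eigenvectors with the cactus group action on crystals. Mukhin, Tarasov and Varchenko [MTV] proved reality of the critical points in type $A$. Thimbles of $\Phi$ were used in [GW, LR] to compute braid group actions.

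For generic marked points, the number of critical points is known to equal the tensor product multiplicity for $\mathfrak{sl}_2$ [ScV] and for vector representations of classical Lie algebras [MV1, LMV]. It can be smaller in general [MV2].

**New results.** Theorem A constructs the dual canonical basis from the vanishing cycles of $\Phi$, in every symmetrizable type. Theorem B shows that the thimble of each isolated critical point is exactly one dual canonical basis vector. This is an identity over $\mathbb Z[q^{\pm1}]$, not only at $q=0$. Theorem C shows that, after adding generic marked points, every basis vector comes from an ordinary critical point and so is represented by a single cell.

The canonical basis is determined by integrality, bar invariance, and a condition at $q=0$ [Ka, L]. In [FKV] the bar involution is identified with complex conjugation. Our main observation is that the condition at $q=0$ is also geometric: *the powers of $q$ occurring in the class of a cycle are bounded by the range of $\arg\Phi$ on that cycle* (Proposition 6). On a thimble, $\arg\Phi$ is essentially constant.

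## 2. Statement of the results

### The module

Let $\mathfrak g$ be a symmetrizable Kac–Moody algebra with simple roots $\alpha_i$ ($i\in I$), where $(\alpha_i,\alpha_i)=2d_i$ and $d_i\in\mathbb Z_{>0}$. Fix dominant integral weights $\lambda_1,\dots,\lambda_n$, real numbers $z_1<\dots<z_n$, and a sum $\nu=\alpha_{i(1)}+\dots+\alpha_{i(m)}$ with $m\ge1$. Put $\mu=\sum\lambda_k-\nu$. The letters $r,s$ index $1,\dots,m$, and we write $\alpha_r$ for $\alpha_{i(r)}$.

We use Lusztig's conventions [L] with $q=v^{-1}$, and put $A=\mathbb Z[q^{\pm1}]$. Let
$$V=V(\lambda_1)\otimes\dots\otimes V(\lambda_n)$$
be the tensor product of irreducible $U_q(\mathfrak g)$-modules over $\mathbb Q(q)$. Let $(\,,)$ be the product of their contravariant forms [L, §19.1]. Let $B$ be the canonical basis of $V_\mu$ ([L, §27.3], [BW]), and let $B^*=\{b^*\}\subset V_\mu$ be the dual basis. Write $B^*_{\rm sing}$ for the set of $b^*$ killed by all $E_i$.

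We use the following hypothesis.

**(H)** The weight $\mu$ is dominant, and $(\beta,\beta+\mu)\ge0$ for all $\beta$ in the root lattice with $0\le\beta\le\nu$.

In finite and affine type, (H) says only that $\mu$ is dominant. In every type it holds when $\lambda_n$ is sufficiently dominant. In that case the singular vectors model a whole weight space of $V(\lambda_1)\otimes\dots\otimes V(\lambda_{n-1})$ with its canonical basis (Lemma 7), and $z_n$ plays the role of the auxiliary point $0$ of [FKV]. So all weight spaces of all tensor products are covered.

### The cycles

The master function is
$$\Phi(t)=\prod_{r<s}(t_r-t_s)^{(\alpha_r,\alpha_s)}\prod_{r,k}(t_r-z_k)^{-(\alpha_r,\lambda_k)}.$$
Let $e_H$ be its exponent along a hyperplane $H$. Let $X\subset\mathbb C^m$ be the complement of the hyperplanes with $e_H\neq0$. Call $i(r)$ the *colour* of $t_r$. The group $G$ of colour-preserving permutations acts freely on $X$. Put
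$$Y=X/G,\qquad \hat Y=\{(y,u)\in Y\times\mathbb C: e^{2u}=\Phi(y)^2\},\qquad W(y,u)=u.$$
Let $q$ act on $\hat Y$ by $u\mapsto u+\pi\mathrm i$. A bar over a cycle denotes complex conjugation.

All homology has coefficients in the integral sign local system of $G$. Thus chains are $G$-anti-invariant chains upstairs, and intersection numbers are those upstairs divided by $|G|$. We orient $\mathbb C^m$ by $(\operatorname{Re}t,\operatorname{Im}t)$. For $m$-cycles in $\hat Y$ put
$$\langle\gamma,C\rangle=\sum_{j\in\mathbb Z}(\gamma\cdot q^jC)\,q^j .$$

A *chamber* is a component $D$ of $X\cap\mathbb R^m$. Choose generic points $x_D\in D$, equivariantly under $G$. Let $\Delta_D$ and $\nabla_D$ be the images of $D$ and of $x_D+\mathrm i\mathbb R^m$. Give both the standard orientation, and lift them to $\hat Y$ so that $W$ is real at $x_D$. They depend only on the $G$-orbit of $D$, and sums over $D$ will run over orbits.

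List the coordinates of $x_D$ and the points $z_k$ from left to right. Writing $i(r)$ for $t_r$ and $\mathbf k$ for $z_k$ gives a *word* $w$. Define $v_w\in V_\mu$ by starting from $1$ in the trivial module and reading $w$ from left to right:

- at a colour $i$, apply $F_i$;
- at a letter $\mathbf k$, tensor on the right with the highest weight vector $v_{\lambda_k}$.

These are the monomials used in [We]. The operations attached to two letters commute when the corresponding exponent is zero. So $v_D:=v_w$ depends only on $D$.

The bounded $\Delta_D$ form a basis of the relative homology used in [FKV], and the $\nabla_D$ are dual to them. The numbers $\langle\gamma,\nabla_D\rangle$ are therefore the coordinates of a cycle $\gamma$ in that basis.

### The thimbles

By [Ve, Cor. 5.1], $\Phi^2:Y\to\mathbb C^*$ is a locally trivial fibration outside a finite set. So $W$ is a locally trivial fibration outside a set $\Sigma$ which is invariant under translation by $\pi\mathrm i$ and finite modulo it. We enlarge $\Sigma$ so that it contains the critical values and is invariant under conjugation. For large $R$ put
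$$\mathcal H=H_m\big(\hat Y,\{\operatorname{Re}W\ge R\}\big).$$
This $A$-module does not depend on $R$.

After fixing $R$, choose a small $\theta>0$ and then a much smaller $\varepsilon>0$. For $u\in\Sigma$, let $U_u$ be the closed $\varepsilon$-disc about $u$. Let $\ell_u$ be the segment from $u+\varepsilon e^{\mathrm i\theta}$, in direction $e^{\mathrm i\theta}$, to the line $\operatorname{Re}=R$. The sets $U_u\cup\ell_u$ are disjoint. On each of them the imaginary part differs from $\operatorname{Im}u$ by less than half the smallest gap in $\operatorname{Im}\Sigma\cup\pi\mathbb Z$. Put
$$\Lambda_u=H_m\big(W^{-1}(U_u),\,W^{-1}(u+\varepsilon e^{\mathrm i\theta})\big).$$
Transporting the boundary along $\ell_u$ defines the *thimble map* $T_u:\Lambda_u\to\mathcal H$.

A nondegenerate critical point with value $u$ gives a class in $\Lambda_u$, up to sign, whose image is its usual Lefschetz thimble. The group $\Lambda_u$ also contains the cycles that vanish at infinity. For $a\in\Lambda_u$ and $a'\in\Lambda_{\bar u}$, the cycles $a$ and $\overline{a'}$ have their boundaries in different fibres. So the intersection number $a\cdot\overline{a'}\in\mathbb Z$ is defined.

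**Theorem A.** *Assume* (H). *For each $\gamma\in\mathcal H$ there is a unique $[\gamma]\in V_\mu$ such that*
$$([\gamma],v_D)=\langle\gamma,\nabla_D\rangle\quad\text{for all }D.\tag{1}$$

1. *The set $B^*_{\rm sing}$ is a basis of $V_\mu^{\rm sing}$, and its $A$-span is the image of $\gamma\mapsto[\gamma]$.*
2. *We have $[T_u\Lambda_u]=0$ unless $\operatorname{Im}u\in\pi\mathbb Z$. There is a partition $B^*_{\rm sing}=\bigsqcup_{u\in\Sigma\cap\mathbb R}B_u^*$, possibly with empty parts, such that $[T_u\Lambda_u]=\mathbb ZB^*_u$.*
3. *For real $u$ and $a\in\Lambda_u$, we have $[T_ua]\in\pm B^*_u$ if and only if $a\cdot\bar a=\pm1$.*

Thus the dual canonical basis consists, up to sign, of the classes of thimbles with $a\cdot\bar a=\pm1$.

**Theorem B.** *Assume* (H). *Every isolated critical point $p\in Y$ of the master function is nondegenerate and is fixed by complex conjugation. Lift $p$ so that $W(p)$ is real. Then its thimble $T_p$, suitably oriented, satisfies*
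$$[T_p]=b(p)^*$$
*for some $b(p)\in B$, and $p\mapsto b(p)$ is injective. Equivalently, the coefficient of $b(p)$ in the monomial $v_D$ is $\langle T_p,\nabla_D\rangle$.*

*The class $[T_p]$ is unchanged if $\theta$ is replaced by $-\theta$. The opposite thimble $T_p^\vee$, over the ray $W(p)-e^{\mathrm i\theta}\mathbb R_{\ge0}$, represents $b(p)$ itself: suitably oriented, it satisfies $\langle\gamma,T^\vee_p\rangle=([\gamma],b(p))$ for all $\gamma\in\mathcal H$.*

**Theorem C.** *Let $\mathfrak g,\lambda_1,\dots,\lambda_n,\nu$ be arbitrary. Add $m+1$ marked points, with weights $\lambda_{n+1},\dots,\lambda_{n+m+1}$. There is a nonempty Zariski open set of positions $z_1,\dots,z_{n+m+1}$ and new weights with the following property. If the positions are real and increasing, and the new weights are integral and sufficiently dominant, then $p\mapsto b(p)^*$ is a bijection from the isolated critical points onto $B^*_{\rm sing}$ for the enlarged tensor product.*

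**Corollary D.** *Let $b$ be any canonical basis element of weight $\mu$ in $V(\lambda_1)\otimes\dots\otimes V(\lambda_n)$. The enlarged master function of Theorem C has a real nondegenerate critical point $p$ such that, for every word $w$, the coefficient of $b$ in $v_w$ is $\langle T_p,\nabla_{w'}\rangle$. Here $w'$ is $w$ followed by the new marked points.*

For example, take $\mathfrak{sl}_2$ with $\lambda_1=\lambda_2=1$ and $m=1$. Then $\Phi=1/((t-z_1)(t-z_2))$. The thimble is the interval $(z_1,z_2)$, and its class is $Fv\otimes v-q\,v\otimes Fv$.

Hypothesis (H) is assumed in Sections 4–6. A sign $\pm$ in a formula of Sections 4 and 5 depends only on $m$.

## 3. Algebraic preliminaries

Let $k_i$ act on vectors of weight $\zeta$ by $q^{(\alpha_i,\zeta)}$. Then
$$F_i(x\otimes y)=F_ix\otimes k_iy+x\otimes F_iy.\tag{2}$$
The adjoint of $(1-q^{2d_i})F_i$ on $V$ is $\partial_i=(q^{-d_i}-q^{d_i})k_iE_i$. Hence $V^{\rm sing}=(FV)^\perp$, where $FV=\sum_iF_iV$.

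We use these standard facts ([L, §§19.3, 27.3], [BW, §2]).

**(B1)** $B$ is an $A$-basis of the weight $\mu$ part $V_A$ of the tensor product of Lusztig's integral forms. If $b$ is canonical, then so is $b\otimes v_\lambda\in V\otimes V(\lambda)$.

**(B2)** $B$ is fixed by an antilinear involution $\Psi$ which commutes with the $F_i$ and satisfies $\Psi(x\otimes v_\lambda)=\Psi(x)\otimes v_\lambda$. So the coefficients $(b^*,v_w)$ are invariant under $q\mapsto q^{-1}$.

**(B3)** $(b,b')\in\delta_{bb'}+q\mathbb Z[q]$.

**(B4)** $V_A$ is spanned by the *divided words*. These are obtained from the $v_w$ by replacing disjoint runs $F_i^c$ by $F_i^c/[c]_i!$.

Fact (B4) follows from (2) by induction: for $f\in U_q^-$, the vector $f(x\otimes v_\lambda)$ equals $x\otimes fv_\lambda$ plus terms whose second factor has higher weight. We refer to this as *triangularity*.

Let $A'\subset\mathbb Z((q))$ be the localization of $A$ at $1+q\mathbb Z[q]$. The quantum factorials and the Gram determinant of $B$ are units of $A'$. Therefore
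$$A'B^*=A'B=\textstyle\sum_DA'v_D.\tag{3}$$
By (B3), $(b^*,b'^*)\in\delta_{bb'}+q\mathbb Z[[q]]$. For $0\ne x=\sum c_bb^*$, let $\operatorname{val}x$ be the least order of the $c_b$ at $q=0$. Then
$$(x,x)=q^{2\operatorname{val}x}\,(c+O(q)),\tag{4}$$
where $c>0$ is the sum of the squares of the coefficients of $q^{\operatorname{val}x}$ in the $c_b$. In particular $V^{\rm sing}\cap FV=0$.

Let $\mathbf f$ be Lusztig's algebra with its bilinear form [L, §1.2], and let $\mathbf f^+$ be its augmentation ideal. Give $\mathbf f\otimes V$ the product form. Let $F_i$ act on $\mathbf f$ by left multiplication by the $i$-th generator, and on $\mathbf f\otimes V$ by (2). Define $\tilde v_D$ in the same way as $v_D$, but starting from $1\in\mathbf f$. Then
$$\tilde v_D\in1\otimes v_D+\mathbf f^+\otimes V.$$
By triangularity, the vectors $\tilde v_w$ with $w$ beginning with a colour span the part of $\mathbf f^+\otimes V$ of total degree $\nu$.

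Put $\kappa=\prod_r(1-q^{(\alpha_r,\alpha_r)})$. Let $e(D,D')$ be the sum of $e_H$ over the hyperplanes separating $D$ from $D'$. The next lemma identifies the form with Varchenko's form of a real arrangement [V3].

**Lemma 1.** $\kappa\,(\tilde v_D,\tilde v_{D'})=\sum_{\sigma\in G}q^{-e(D,\sigma D')}$.

*Proof.* Write $\partial_i$ for the adjoint of $(1-q^{2d_i})F_i$ on each space. On $\mathbf f$ we have [L, 1.2.13]
$$\partial_iF_j=q^{-(\alpha_i,\alpha_j)}F_j\partial_i+\delta_{ij}.\tag{5}$$
On $V(\lambda)$ the same relation holds with last term $\delta_{ij}(1-k_i^2)$. On a tensor product, $\partial_i=\partial_i\otimes k_i+1\otimes\partial_i$. Multiplying out, the mixed terms cancel and the last terms add up to $\delta_{ij}(k_i^2+1-k_i^2)$. So (5) holds on every $\mathbf f\otimes V(\lambda_1)\otimes\dots\otimes V(\lambda_k)$. Also
$$\partial_i(x\otimes v_\lambda)=q^{(\alpha_i,\lambda)}\partial_ix\otimes v_\lambda .$$

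It follows that $\partial_i\tilde v_{w'}$ is the sum over all ways of deleting one letter $i$ from $w'$. Each term has weight $q^{-e}$, where $e$ is the sum of the exponents between the deleted letter and the letters to its right.

If $w$ ends in $i$, this gives a recursion for $\kappa(\tilde v_w,\tilde v_{w'})$. The right side of the lemma satisfies the same recursion: group its terms by the position in $\sigma D'$ of the last variable of $D$. The case where $w'$ ends in a colour is symmetric. If both words end in the same marked point, deleting it changes neither side. Induction on the length finishes the proof. ∎

## 4. From cycles to vectors

Suppose some of the variables are grouped into clusters with root sums $\beta_1,\dots,\beta_c$. Let the remaining variables, together with all the $z_k$, form one more cluster. Put $\beta=\sum\beta_j$. The sum of the exponents of the factors of $\Phi$ joining different clusters is
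$$e=\sum_{j<j'}(\beta_j,\beta_{j'})-(\beta,\beta+\mu)=-\tfrac12(\beta,\beta+\mu)-\tfrac12\sum_j(\beta_j,\beta_j+\mu).\tag{6}$$
By (H), $e\le0$. If $c\ge1$ and every $\beta_j$ is a simple root, then $e<0$.

**Lemma 2.** *Let $K\subset\mathbb R^m$ be compact and disjoint from the hyperplanes with $e_H<0$. Then $|\Phi|$ is bounded on $K+\mathrm i\mathbb R^m$.*

*Proof.* Put $y=\operatorname{Im}t$, $y_0=0$ and $\alpha_0=-\sum\lambda_k$. Up to a constant factor, $|\Phi|$ is at most
$$\prod_{0\le r<s\le m}\max(1,|y_r-y_s|)^{(\alpha_r,\alpha_s)}.$$
For $\rho\ge1$, join $r$ and $s$ when $|y_r-y_s|\le\rho$, and call the connected components clusters. Let $\rho_{rs}$ be the least $\rho\ge1$ for which $r$ and $s$ lie in one cluster. Then
$$\rho_{rs}\le\max(1,|y_r-y_s|)\le m\rho_{rs}.$$
So the logarithm of the product is $O(1)+\int_1^\infty e(\rho)\,d\rho/\rho$, where $e(\rho)\le0$ is given by (6). ∎

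For large $R$, then, $\nabla_D$ misses $\{\operatorname{Re}W\ge R\}$. Hence $\langle\gamma,\nabla_D\rangle\in A$ is defined for $\gamma\in\mathcal H$, and it does not depend on the choice of $x_D$.

Let $\hat Y_\infty\subset\hat Y$ be the set where $\max|t_r|>\max|z_k|$.

**Lemma 3.**

(a) *Some $P\in1+q\mathbb Z[q]$ annihilates $H_*(\{\operatorname{Re}W\ge R\})$. Hence $A'\otimes H_m(\hat Y)\cong A'\otimes\mathcal H$.*

(b) $A'\otimes H_*(\hat Y_\infty)=0$.

*Proof.* (a) This space is homotopy equivalent to a fibre of $W$, which is an algebraic variety. Its homology is thus a finitely generated abelian group. So the endomorphism $q^{-1}$ satisfies a monic integer polynomial, which gives $P$.

(b) For $1\le j\le m$, let $O_j$ be the open set where, for some $\rho>\max|z_k|$, exactly $j$ variables have modulus $>\rho$ and the rest have modulus $<\rho$. These sets cover $\hat Y_\infty$.

On any intersection of them involving $O_j$, rotate the $j$ outer variables once about the origin. This preserves all moduli. On the open and closed part where the outer variables have a given root sum, the rotation is a homotopy from the identity to $q^{2e}$, with $e<0$ by (6). Since $1-q^{2e}$ is a unit of $A'$, the localized homology of each intersection vanishes. Mayer–Vietoris completes the proof. ∎

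The next statement is a version, adapted to real points, of Varchenko's identification of the intersection form with the contravariant form [V1].

**Proposition 4.** *For $\gamma\in H_m(\hat Y)$ there is a unique $[\gamma]\in V_\mu$ satisfying* (1). *It is singular, and*
$$[\gamma]=\pm\kappa\sum_D\langle\gamma,\Delta_D\rangle v_D,\qquad([\gamma],[\gamma'])=\pm\kappa\,\langle\gamma,\overline{\gamma'}\rangle.\tag{7}$$

*Proof.* Uniqueness holds because the $v_D$ span $V_\mu$.

Work in the region where all $|\operatorname{Re}t_r|<C$, with $C$ large. There the set $\operatorname{Im}t=0$ is a closed submanifold with convex components, and the $\nabla_D$ are normal fibres to it. Multiplying $\operatorname{Im}t$ by a positive number preserves $X$. So the Thom isomorphism shows that, for every $C'>0$, the $m$-th homology of the region relative to $\{|\operatorname{Im}t|>C'\}$ is free over $A$ on the $\nabla_D$. In this group
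$$\gamma=\sum_Dc_D\nabla_D,\qquad c_D=\pm\langle\gamma,\Delta_D\rangle.\tag{8}$$

Rotate $\nabla_{D'}$ about $x_{D'}$ to $\nabla'_{D'}=x_{D'}+e^{3\pi\mathrm i/4}\mathbb R^m$. This is a proper homotopy in $X$, so it does not change the pairing with $\gamma$. Since $\operatorname{Im}t$ is bounded on the part of $\nabla'_{D'}$ in our region, we may compute that pairing from (8).

In $X$, the planes $x_D+\mathrm i\mathbb R^m$ and $x_{D'}+e^{3\pi\mathrm i/4}\mathbb R^m$ meet transversally in exactly one point, always with the same sign. Let $h$ be the real affine equation of a hyperplane. Follow $\arg h$ from $x_D$, and from $x_{D'}$, to the intersection point.

- If $h(x_D)$ and $h(x_{D'})$ have the same sign, the two changes of argument are equal.
- If they have opposite signs, the change from $x_{D'}$ exceeds the change from $x_D$ by $\pi$.

Summing over $G$ and using Lemma 1, we get
$$\langle\nabla_D,\nabla'_{D'}\rangle=\pm\sum_{\sigma\in G}q^{-e(D,\sigma D')}=\pm\kappa\,(\tilde v_D,\tilde v_{D'}).$$
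So $\tilde x=\pm\kappa\sum c_D\tilde v_D$ satisfies $(\tilde x,\tilde v_{D'})=\langle\gamma,\nabla_{D'}\rangle$ for all $D'$.

If $D'$ is unbounded, this pairing is zero, because $x_{D'}$ can be moved to infinity. This applies to all words that begin or end with a colour. The words beginning with a colour give $\tilde x\perp\mathbf f^+\otimes V$. Hence $\tilde x=1\otimes x$ with $x=\pm\kappa\sum c_Dv_D$, and $[\gamma]=x$ satisfies (1). The words ending with a colour give $x\perp FV$, so $x$ is singular.

Conjugation inverts $q$. It multiplies both the ambient orientation and $\nabla_D$ by $(-1)^m$. Thus $\langle\nabla_D,\overline{\gamma'}\rangle=\pm\langle\gamma',\nabla_D\rangle$. By (8), with $C$ and $C'$ large,
$$\langle\gamma,\overline{\gamma'}\rangle=\pm\sum_Dc_D\,([\gamma'],v_D)=\pm\kappa^{-1}([\gamma],[\gamma']).\qquad∎$$

By Lemma 3(a), $\gamma\mapsto[\gamma]$ extends to an $A$-linear map $\mathcal H\to V_\mu^{\rm sing}$ satisfying (1).

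**Proposition 5.** *For $\gamma\in\mathcal H$ we have $[\gamma]=\sum c_b(q)\,b^*$ with $c_b\in A$, and $[\bar\gamma]=\sum c_b(q^{-1})\,b^*$.*

*Proof.* The orientation rules just stated show that $\langle\bar\gamma,\nabla_D\rangle$ is obtained from $\langle\gamma,\nabla_D\rangle$ by $q\mapsto q^{-1}$. With (B2) this proves the second claim.

For the first, take a word $w$ with chosen runs of equal colours, read from a point $x$ of a chamber $D$. By (B1) and (B4), it suffices to show that $\langle\gamma,\nabla_D\rangle$ is divisible in $A$ by the product of the quantum factorials of the runs.

Let $x^0$ be obtained from $x$ by replacing the coordinates in each run by their average. Consider
$$\{(\tau,y)\in[0,1]\times\mathbb R^m:(1-\tau)x^0+\tau x+\mathrm iy\in X\}.$$
This manifold retracts onto $\tau=1$, so it is contractible and lifts to $\hat Y$. It maps properly to $Y$, and $|\Phi|$ is bounded on it by Lemma 2. So in the pairing with $\gamma$ we may replace $\nabla_D$ by the end $\tau=0$.

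That end is a disjoint union of cones, one for each ordering of the $y$-coordinates within the runs. With sign coefficients, all the cones define the same chain in $Y$. Their lifts differ: reversing the order of two $y$-coordinates in a run of colour $i$ changes the argument of their difference from $\pi/2$ to $-\pi/2$, and so multiplies the lift by $q^{-2d_i}$. The arguments of the other factors are only permuted. A run of length $c$ therefore contributes the factor
$$\sum_{\sigma\in S_c}q^{-2d_i\operatorname{inv}(\sigma)},$$
which is a power of $q$ times $[c]_i!$. ∎

## 5. The phase estimate and Theorem A

**Proposition 6.**

(a) *Suppose $\gamma\in\mathcal H$ is represented by a relative cycle on which $h\le\operatorname{Im}W\le h'$. Then the coefficients of $[\gamma]$ in $B^*$ involve only powers $q^j$ with $h\le j\pi\le h'$.*

(b) *Let $a\in\Lambda_u$ and $a'\in\Lambda_{u'}$, with $\operatorname{Im}u'=-\operatorname{Im}u$. Then $([T_ua],[T_{u'}a'])\in\mathbb Z[[q]]$. Its constant term is $\pm\,a\cdot\overline{a'}$ if $u'=\bar u$, and is $0$ otherwise.*

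*Proof.* (a) Let $P$ be as in Lemma 3. The set $\{\operatorname{Re}W\ge R,\ \operatorname{Im}W\ge h\}$ is stable under $q$, and its inclusion in $\{\operatorname{Re}W\ge R\}$ is a homotopy equivalence. So $P(q)\partial\gamma=\partial\eta$ for a chain $\eta$ in this set. Then
$$\tilde\gamma=P(q)\gamma-\eta$$
is a compact cycle on which $\operatorname{Im}W\ge h$, and $[\tilde\gamma]=P[\gamma]$.

On $q^j\overline{\tilde\gamma}$ we have $\operatorname{Im}W\le j\pi-h$. So this cycle misses $\tilde\gamma$ unless $j\pi\ge2h$. Since $\kappa P^{-2}\in1+q\mathbb Z[[q]]$, formula (7) shows that $([\gamma],[\gamma])$ has order at least $2h/\pi$. By (4), $\operatorname{val}[\gamma]\ge h/\pi$. Applying this to $\bar\gamma$ and using Proposition 5 gives the upper bound.

(b) Make the same construction for $\gamma=T_ua$, choosing $\eta$ in the quadrant whose corner is the endpoint of $\ell_u$. Apart from the part $a$ over $U_u$, the cycle $\tilde\gamma$ lies over $\{\operatorname{Im}>\operatorname{Im}u\}$. It also avoids the other discs centred on the line $\operatorname{Im}=\operatorname{Im}u$.

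Do the same for $\gamma'=T_{u'}a'$. Apart from $\overline{a'}$ over $U_{\overline{u'}}$, the cycle $\overline{\tilde\gamma'}$ lies over $\{\operatorname{Im}<\operatorname{Im}u\}$, and it avoids the other discs on that line.

Hence $\tilde\gamma$ misses $q^j\overline{\tilde\gamma'}$ for $j<0$. For $j=0$ they can meet only over $U_u\cap U_{\overline{u'}}$. Now apply (7). ∎

**Proof of Theorem A.** The plane deformation retracts onto the union of $\{\operatorname{Re}\ge R\}$ and the sets $U_u\cup\ell_u$. The map $W$ is a fibration outside the discs. So by excision the groups $T_u\Lambda_u$ generate $\mathcal H$.

Put $N_u=[T_u\Lambda_u]$. Then $N_{u+\pi\mathrm i}=qN_u$. By Propositions 5 and 6(a), $N_u=0$ if $\operatorname{Im}u\notin\pi\mathbb Z$, and $N_u\subset\mathbb ZB^*$ if $u$ is real.

On $\mathbb ZB^*$, the constant term of $(\,,)$ is the Euclidean form for which $B^*$ is orthonormal. By Proposition 6(b), the $N_u$ with $u$ real are mutually orthogonal for this form. So the image of $\mathcal H$ is $AN$, where
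$$N=\bigoplus_{u\in\Sigma\cap\mathbb R}N_u\subset\mathbb ZB^*.$$

We claim that $N=\mathbb ZB^*_{\rm sing}$. Let $D$ be a bounded chamber. By Lemma 3(b), the class of $\nabla_D$ in $H_m(\hat Y,\hat Y_\infty)$ comes from some $\gamma_D\in A'\otimes H_m(\hat Y)$. Bounded chambers lie in $[z_1,z_n]^m$, so they miss $\hat Y_\infty$. Thus $\langle\gamma_D,\Delta_{D'}\rangle=\pm\delta_{DD'}$ for bounded $D'$.

An unbounded chamber $D'$ has a word that begins or ends with a colour, so $v_{D'}\in FV$. By (7), therefore, $[\gamma_D]\equiv\pm\kappa v_D$ modulo $FV$. Together with (3), this shows that every $b^*\in B^*$ can be written as
$$b^*=y+y',\qquad y\in A'N,\quad y'\in FV\cap A'B^*.\tag{9}$$

Since $y$ is singular, $(y,y)+(y',y')=(b^*,b^*)=1+O(q)$. Each nonzero summand has a positive integer leading coefficient, by (4). So one of $y,y'$ is zero modulo $q$, and the other is congruent to $b^*$.

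- If $y\equiv b^*$, then $b^*\in N$, because every coefficient of the $q$-expansion of $y$ lies in $N$.
- If $y\equiv0$, then $(x,b^*)=(x,y)\equiv0$ for all $x\in N$. So $b^*$ occurs in no element of $N$.

Thus $N$ is spanned by a subset of $B^*$. By (9) and $V^{\rm sing}\cap FV=0$, it spans $V^{\rm sing}_\mu$ over $\mathbb Q(q)$. This proves the claim and part 1.

A vector of norm one in an orthogonal sum of integral Euclidean lattices lies in a single summand. So each $b^*\in N$ lies in exactly one $N_u$, which proves part 2. By Proposition 6(b), $|a\cdot\bar a|$ is the sum of the squares of the coefficients of $[T_ua]$. This proves part 3. ∎

**Lemma 7.** *Write $V=V'\otimes V(\lambda_n)$. If $\lambda_n$ is sufficiently dominant, then $B^*_{\rm sing}$ consists of the vectors $(b\otimes v_{\lambda_n})^*$, where $b$ runs through the canonical basis of $V'_{\mu-\lambda_n}$.*

*Proof.* In degrees $\le\nu$, the module $V(\lambda_n)$ agrees with the Verma module. Triangularity then gives
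$$V_\mu=(V'_{\mu-\lambda_n}\otimes v_{\lambda_n})\oplus(FV)_\mu .$$
By Theorem A(1), the second summand is spanned by the elements of $B$ whose duals are not singular. By (B1), the first is spanned by the canonical elements $b\otimes v_{\lambda_n}$. ∎

## 6. Proof of Theorem B

For $a\in\Lambda_u$, let $a^-$ be the class obtained by moving its boundary along the short arc of $\partial U_u$ to the fibre over $u+\varepsilon e^{-\mathrm i\theta}$. Let $T_u^-a^-$ be its thimble in direction $e^{-\mathrm i\theta}$.

**The two directions agree.** Let $u$ be real, and define an involution $\iota$ of $\Lambda_u$ by $\bar a=(\iota a)^-$. The difference $T^-_ua^--T_ua$ lies over the boundary of the region enclosed by $\ell_u$, $\bar\ell_u$, the short arc and the line $\operatorname{Re}=R$. The points of $\Sigma$ in this region are the real $u'>u$. The retraction argument of Section 5, applied to the region, shows that the difference belongs to $\sum_{u'>u}T_{u'}\Lambda_{u'}$.

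Since $[T_ua]$ has integer coefficients, Proposition 5 gives
$$[T_ua]=[\overline{T_ua}]=[T_u^-(\iota a)^-]\in[T_u\iota a]+\bigoplus_{u'>u}N_{u'}.$$
The sum of the $N_{u'}$ over all real $u'$ is direct. So for all $a\in\Lambda_u$,
$$[T_ua]=[T_u\iota a],\qquad[T^-_ua^-]=[T_ua].\tag{10}$$

**Local facts.** Let $p\in\hat Y$ be an isolated critical point, with $u=W(p)$. Define $\Lambda_p$ in the same way as $\Lambda_u$, but inside a Milnor ball about $p$. We use three classical results.

- $\Lambda_p$ is free, of rank equal to the Milnor number.
- The Seifert form $L(a,a')=a\cdot(a')^-$ on $\Lambda_p$ is unimodular, and the monodromy or its inverse is $\pm L^{-1}L^{T}$ [AGV, §2].
- The trace of the monodromy, and of its inverse, is $\pm1$ [A].

**Reality.** Conjugation maps $\Lambda_{\bar p}$ onto $\Lambda_p^-$. By Proposition 6(b) and the nondegeneracy of $L$, the map $a\mapsto[T_ua]$ is injective on $\Lambda_p$. Theorem A(2) now gives $\operatorname{Im}u\in\pi\mathbb Z$. Changing the lift, we may assume that $u$ is real.

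Suppose $\bar p\ne p$. Then the two Milnor balls are disjoint, so $a\cdot\bar a=0$ for every $a\in\Lambda_p$. The integer vector $[T_ua]$ then has Euclidean norm zero, which contradicts injectivity. So $\bar p=p$.

**Nondegeneracy.** By (10) and injectivity, $\iota$ is the identity on $\Lambda_p$. Hence $L(a,a')=a\cdot\overline{a'}$, and this is symmetric by Proposition 6(b). The monodromy is therefore $\pm\mathrm{Id}$. Its trace is $\pm1$, so the Milnor number is $1$.

**The thimble.** Let $a_p$ generate $\Lambda_p$. Then $a_p\cdot\bar a_p=\pm1$, so $[T_p]=\pm b(p)^*$ by Theorem A(3). Distinct critical points have different critical values or disjoint Milnor balls. By Proposition 6(b) their classes are orthogonal modulo $q$, so $p\mapsto b(p)$ is injective. Independence of the sign of $\theta$ is (10).

**The opposite thimble.** By $A$-linearity it suffices to treat $\gamma=T_{u'}a$ with $0\le\operatorname{Im}u'<\pi$. If $u'\ne u$, then $([\gamma],b(p))=0$ by Theorem A. Also $\gamma$ misses all translates of $T_p^\vee$, because their images under $W$ are disjoint.

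If $u'=u$, only $T_p^\vee$ itself meets $\gamma$, and only over $U_u$. Move its boundary on $\partial U_u$ from angle $\theta+\pi$ to angle $2\pi-\theta$. This gives $\langle\gamma,T_p^\vee\rangle=\pm\,a\cdot\bar a_p$. By Proposition 6(b), this is the coefficient $([\gamma],b(p))$ of $b(p)^*$ in $[\gamma]$, up to a sign independent of $a$. ∎

**Remark.** Reality of isolated critical points holds without (H). Add a marked point $z_{n+1}$ with a fixed, sufficiently dominant weight, and let $z_{n+1}\to+\infty$. Any isolated critical point of the original function is a limit of isolated critical points of the new one, and those are real.

## 7. Completeness of the Bethe ansatz after adding points

We prove Theorem C by studying the characteristic polynomial of the Gaudin Hamiltonians. We show that each irreducible factor has a branch on which the variables $t_r$ lie near distinct new marked points. On such a branch a critical point visibly exists.

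In this section modules are over $\mathfrak g$ itself. For a highest weight module $L$, write $L_\beta$ for the weight space lying $\beta$ below the top. A *variable weight* $\xi$ means the tuple of indeterminates $(\xi,\alpha_i)$.

Choose dual bases $e_\alpha^j,f_\alpha^j$ of the root spaces $\mathfrak g_{\pm\alpha}$. For modules of highest weights $\lambda$ and $\xi$, define the Casimir operator on the component of degrees $(\beta_1,\beta_2)$ by
$$\Omega=(\beta_1,\beta_2)-(\lambda,\beta_2)-(\beta_1,\xi)+\sum_{\alpha>0,\,j}\big(e^j_\alpha\otimes f^j_\alpha+f^j_\alpha\otimes e^j_\alpha\big).$$
We have omitted the usual scalar $(\lambda,\xi)$.

Put $C_\alpha=\sum_jf_\alpha^je_\alpha^j$. An integrable highest weight module is unitary [Kac, Thm. 11.7]. On such a module each $C_\alpha$ is positive semidefinite, and $\sum_iC_{\alpha_i}$ is positive definite on $L_\beta$ for $\beta\ne0$.

Let $\chi$ be a variable weight. For a polynomial in $x$, $\chi$ and other variables, its *top part* is its homogeneous part of highest total degree in $(x,\chi)$. Top parts multiply.

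### Two points

Let $L$ be either a fixed integrable highest weight module or a Verma module $M(\lambda)$ with variable $\lambda$. Let $\xi$ be variable and $\beta\neq0$. On the degree $\beta$ part of $L\otimes M(\xi)$ consider
$$h=(\chi,\beta_2)+\Omega.$$
Let $g$ be a factor of $\det(x-h)$ that is monic in $x$ and polynomial in all the variables. Its top part has the form
$$\prod_{0\le\delta\le\beta}(x-(\chi,\delta))^{n_\delta},\qquad\sum n_\delta=\deg_xg.$$

**Lemma 8.** *Suppose $n_0>0$.*

(a) *We have $n_\delta>0$ for some $\delta\ne0$.*

(b) *If $L=M(\lambda)$ and $\beta$ is not a simple root, then $n_\delta>0$ for some $\delta\ne0,\beta$.*

*Proof.* Put $g_\epsilon=\epsilon^{\deg_x g}g(x/\epsilon,\chi/\epsilon)$. It divides the characteristic polynomial of $h_\epsilon=(\chi,\beta_2)+\epsilon\Omega$. It is homogeneous in $(x,\chi,\epsilon)$, so the sum of its roots has no $\epsilon^2$ term.

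Specialize the variables so that $(\chi,\delta)\neq0$ for $0<\delta\le\beta$. The kernel of $h_0$ is $L_\beta\otimes v_\xi$, and the compression of $\Omega$ to it is the scalar $-(\beta,\xi)$. Also $e^j_\alpha f^{j'}_\alpha v_\xi=\delta_{jj'}(\alpha,\xi)v_\xi$. By second order perturbation theory, the eigenvalues of $h_\epsilon$ that tend to zero are
$$-\epsilon(\beta,\xi)-\epsilon^2\sigma+o(\epsilon^2),$$
where $\sigma$ runs through the eigenvalues on $L_\beta$ of
$$S=\sum_{0<\alpha\le\beta}\frac{(\alpha,\xi)}{(\alpha,\chi)}\,C_\alpha .$$
Let $s$ be the sum of the $n_0$ values of $\sigma$ belonging to roots of $g_\epsilon$.

(a) If only $\delta=0$ occurs, then $s=0$. Take $\chi$ and $\xi$ real and strictly dominant. In the Verma case, take $\lambda$ integral and sufficiently dominant, so that $L$ agrees with the integrable module in degrees $\le\beta$. Then $S$ is positive definite, so $s>0$. This is a contradiction.

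(b) Suppose that only $\delta=0$ and $\delta=\beta$ occur.

First let $\beta=c\alpha_i$ with $c\ge2$. The weight spaces involved are lines, so $n_0=n_\beta=1$ by (a). On $M(\lambda)_\beta$, the operator $C_{\alpha_i}$ is the scalar $c\,((\alpha_i,\lambda)-(c-1)d_i)$. The $\epsilon^2$ coefficient of the second root is obtained from that of the first by exchanging $\lambda$ and $\xi$ and changing the sign. The two coefficients add up to
$$c(c-1)\,d_i\,\frac{(\alpha_i,\xi-\lambda)}{(\alpha_i,\chi)}\neq0,$$
a contradiction.

Otherwise $\beta$ involves at least two simple roots. Choose a real $\xi$ with $(\beta,\xi)=0$ and $(\alpha_i,\xi)\ne0$ for all $i$. Take $\lambda$ as in (a). Put $\chi=\chi_0+\tau\xi$ with $\chi_0$ strictly dominant. For large $\tau$ all the $(\chi,\delta)$ with $0<\delta\le\beta$ are nonzero, and $(\chi,\beta)$ is a nonzero constant independent of $\tau$.

By Hensel's lemma, the factorization $g_0=x^{n_0}(x-(\chi,\beta))^{n_\beta}$ lifts to $\mathbb C[\tau][[\epsilon]][x]$. So $s$ is a polynomial in $\tau$. As $\tau\to+\infty$,
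$$\tau S\longrightarrow\sum_{(\alpha,\xi)\ne0}C_\alpha,$$
and this limit is positive definite. Thus the polynomial $s(\tau)$ is positive for large $\tau$ and tends to zero. This is impossible. ∎

### Many points

For $k\le n$, let $L^k$ be the integrable module of highest weight $\lambda_k$. For $n<k\le n+m$, let $L^k=M(\lambda_k)$ with $\lambda_k$ variable. Let $E$ be the degree $\nu$ part of $\bigotimes_kL^k$. It is the sum of the spaces $E_{\boldsymbol\beta}=\bigotimes_kL^k_{\beta_k}$ over *distributions* $\boldsymbol\beta=(\beta_k)$ with $\sum\beta_k=\nu$.

The twisted Gaudin Hamiltonians and the twisted master function are
$$H_k=(\chi,\beta_k)+\sum_{l\ne k}\frac{\Omega_{kl}}{z_k-z_l},\qquad\Phi_\chi=\Phi\cdot\exp\sum_r(\chi,\alpha_r)t_r .$$

We use the Bethe ansatz theorem ([SV], [RV]; for the twist, [FMTV, §§3, 7]). There is a rational $E$-valued function $\omega(t)$ such that, at every critical point of $\Phi_\chi$,
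$$H_k\,\omega(t)=h_k(t)\,\omega(t),\qquad h_k(t)=\sum_r\frac{(\alpha_r,\lambda_k)}{t_r-z_k}.$$

Call a distribution *spread* if each of the $m$ entries $\beta_k$ with $k>n$ is a simple root. Then $E_{\boldsymbol\beta}$ is a line. The component of $\omega$ on it is, up to sign,
$$\sum\prod_r\frac1{t_r-z_{k(r)}},$$
summed over the bijections $r\mapsto k(r)\in\{n+1,\dots,n+m\}$ with $\beta_{k(r)}=\alpha_r$.

**Proposition 9.** *For generic complex $z$, $\chi$ and $\lambda_{n+1},\dots,\lambda_{n+m}$, the function $\Phi_\chi$ has at least $\dim E$ orbits of nondegenerate critical points.*

*Proof.* Let $c_k$ be indeterminates. Put $H=\sum c_kH_k$ and $Q=\det(x-H)$. The coefficients of $Q$ lie in the polynomial ring in all the parameters with the $z_k-z_l$ inverted, which is a unique factorization domain. The top part of $Q$ is
$$\prod_{\boldsymbol\beta}\Big(x-\sum_kc_k(\chi,\beta_k)\Big)^{\dim E_{\boldsymbol\beta}}.$$
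Different distributions give different linear factors. Let $Q_1$ be a monic irreducible factor of $Q$. Its *support* is the set of distributions occurring in its top part.

*Step 1: the support contains a spread distribution.* Choose $\boldsymbol\beta$ in the support with as many nonzero entries $\beta_k$, $k>n$, as possible. Suppose it is not spread. Then $\beta_l=0$ for some $l>n$. There is also a $k$ with $\beta_k\ne0$ such that either $k\le n$, or $k>n$ and $\beta_k$ is not a simple root.

Put $z_k=0$, $z_l=1$, and $z_j=j\tau$ for $j\ne k,l$. As $\tau\to\infty$, the operator $H$ tends to
$$H^\infty=\sum_jc_j(\chi,\beta_j)+(c_l-c_k)\Omega_{kl}.$$
The coefficients of $Q_1$ are rational in $\tau$, and they stay bounded because its roots do. So $Q_1$ tends to a monic factor of $\det(x-H^\infty)$ with the same top part.

The operator $H^\infty$ preserves $\beta_k+\beta_l$ and every other $\beta_j$. On each resulting block it is a scalar plus $(c_l-c_k)$ times the two-point operator $h$. So each irreducible factor of $\det(x-H^\infty)$ comes from a factor $g$ as in Lemma 8, by an affine change of $x$.

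Apply Lemma 8 to a factor of the limit of $Q_1$ whose support contains $\boldsymbol\beta$. We find that the support of $Q_1$ contains a distribution in which $(\beta_k,0)$ is replaced by $(\beta_k-\delta,\delta)$. Here $\delta\ne0$, and $\delta\ne\beta_k$ if $k>n$. This contradicts the choice of $\boldsymbol\beta$.

*Step 2: a spread distribution gives a critical point.* Let $\boldsymbol\beta$ be spread and in the support of $Q_1$. Its linear factor occurs only once in the top part of $Q$. In particular $Q_1$ divides $Q$ only once.

Choose a bijection $r\mapsto k(r)$ as above. Fix generic parameters, replace $\chi$ by $\chi/\epsilon$, and substitute $t_r=z_{k(r)}+\epsilon y_r$. The critical point equations become
$$(\chi,\alpha_r)-\frac{(\alpha_r,\lambda_{k(r)})}{y_r}+O(\epsilon)=0.$$
They have a nondegenerate solution for small $\epsilon$. At this solution $\omega\ne0$, since one term of its $E_{\boldsymbol\beta}$ component dominates the others.

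So $x(t)=\sum c_kh_k(t)$ is a root of $Q$, and
$$x(t)=\epsilon^{-1}\sum_k c_k(\chi,\beta_k)+O(1).$$
Comparing top parts shows that it is not a root of $Q/Q_1$. Hence $Q_1(x(t))=0$, and this persists for all nearby parameters.

*Step 3: counting.* The orbits of nondegenerate critical points form a variety that is étale over the parameter space. Let $Z$ be the irreducible component through the point found in Step 2. The function field of $Z$, with the $c_k$ adjoined, contains the root $x(t)$ of the irreducible polynomial $Q_1$. So $Z$ has degree at least $\deg_x Q_1$ over the parameter space.

Different factors $Q_1$ give different components, because $Q_1$ is the minimal polynomial of $x(t)$ on $Z$. Since $Q$ has no repeated factor, the total degree is at least $\deg_x Q=\dim E$. ∎

**Proof of Theorem C.** Take generic parameters as in Proposition 9. Add a last point $z_{n+m+1}=\tau$ with weight $\tau\chi$. Up to a constant, it multiplies $\Phi$ by $\prod_r(1-t_r/\tau)^{-\tau(\chi,\alpha_r)}$. This tends to the exponential factor of $\Phi_\chi$ as $\tau\to\infty$.

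Nondegenerate critical points persist under small perturbations. So the untwisted master function with $n+m+1$ points has at least $\dim E$ nondegenerate critical orbits on a nonempty open set of complex parameters. This condition is constructible, so it holds on a nonempty Zariski open set.

Real increasing positions and sufficiently dominant integral weights are Zariski dense. For such parameters (H) holds. Quantum and classical integrable modules have the same characters, so Lemma 7 gives $|B^*_{\rm sing}|=\dim E$. The injection of Theorem B is therefore a bijection. ∎

**Proof of Corollary D.** By (B1), the vector $b'=b\otimes v_{\lambda_{n+1}}\otimes\dots\otimes v_{\lambda_{n+m+1}}$ is canonical. Its dual is singular by Lemma 7. So $b'=b(p)$ for some critical point $p$, by Theorem C. The coefficient of $b$ in $v_w$ equals the coefficient of $b'$ in $v_{w'}$, which is $\langle T_p,\nabla_{w'}\rangle$ by Theorem B. ∎

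## References

[A] N. A'Campo, Le nombre de Lefschetz d'une monodromie, *Indag. Math.* 35 (1973).

[AGV] V. Arnold, S. Gusein-Zade, A. Varchenko, *Singularities of Differentiable Maps*, Vol. II, Birkhäuser, 1988.

[BFS] R. Bezrukavnikov, M. Finkelberg, V. Schechtman, *Factorizable Sheaves and Quantum Groups*, Lecture Notes in Math. 1691, 1998.

[BM] S. Bigelow, J. Martel, Quantum groups from homologies of configuration spaces, arXiv:2405.06982.

[BW] H. Bao, W. Wang, Canonical bases in tensor products revisited, *Amer. J. Math.* 138 (2016); arXiv:1403.0039.

[FKV] I. Frenkel, A. Kirillov Jr., A. Varchenko, Canonical basis and homology of local systems, arXiv:q-alg/9703007.

[FMTV] G. Felder, Y. Markov, V. Tarasov, A. Varchenko, Differential equations compatible with KZ equations, *Math. Phys. Anal. Geom.* 3 (2000); arXiv:math/0001184.

[GW] D. Gaiotto, E. Witten, Knot invariants from four-dimensional gauge theory, *Adv. Theor. Math. Phys.* 16 (2012).

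[HKRW] I. Halacheva, J. Kamnitzer, L. Rybnikov, A. Weekes, Crystals and monodromy of Bethe vectors, *Duke Math. J.* 169 (2020).

[Ka] M. Kashiwara, On crystal bases of the $q$-analogue of universal enveloping algebras, *Duke Math. J.* 63 (1991).

[Kac] V. Kac, *Infinite Dimensional Lie Algebras*, 3rd ed., Cambridge University Press, 1990.

[KK] M. Khovanov, G. Kuperberg, Web bases for sl(3) are not dual canonical, *Pacific J. Math.* 188 (1999).

[L] G. Lusztig, *Introduction to Quantum Groups*, Birkhäuser, 1993.

[LMV] K. Lu, E. Mukhin, A. Varchenko, On the Gaudin model associated to Lie algebras of classical types, arXiv:1512.08524.

[LR] P. Liu, W.-D. Ruan, Yang–Yang functions, monodromy and knot polynomials, arXiv:2009.12243.

[MTV] E. Mukhin, V. Tarasov, A. Varchenko, The B. and M. Shapiro conjecture in real algebraic geometry and the Bethe ansatz, *Ann. of Math.* 170 (2009).

[MV1] E. Mukhin, A. Varchenko, Norm of a Bethe vector and the Hessian of the master function, *Compos. Math.* 141 (2005).

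[MV2] E. Mukhin, A. Varchenko, Multiple orthogonal polynomials and a counterexample to the Gaudin Bethe Ansatz Conjecture, *Trans. Amer. Math. Soc.* 359 (2007).

[RV] N. Reshetikhin, A. Varchenko, Quasiclassical asymptotics of solutions to the KZ equations, in *Geometry, Topology, and Physics*, International Press, 1995.

[ScV] I. Scherbak, A. Varchenko, Critical points of functions, $\mathfrak{sl}_2$ representations, and Fuchsian differential equations with only univalued solutions, *Mosc. Math. J.* 3 (2003).

[SV] V. Schechtman, A. Varchenko, Arrangements of hyperplanes and Lie algebra homology, *Invent. Math.* 106 (1991).

[V1] A. Varchenko, *Multidimensional Hypergeometric Functions and Representation Theory of Lie Algebras and Quantum Groups*, World Scientific, 1995.

[V2] A. Varchenko, Asymptotic solutions to the Knizhnik–Zamolodchikov equation and crystal base, *Comm. Math. Phys.* 171 (1995).

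[V3] A. Varchenko, Bilinear form of real configuration of hyperplanes, *Adv. Math.* 97 (1993).

[Ve] J.-L. Verdier, Stratifications de Whitney et théorème de Bertini–Sard, *Invent. Math.* 36 (1976).

[We] B. Webster, Knot invariants and higher representation theory, *Mem. Amer. Math. Soc.* 250 (2017).
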